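# Quantum order by disorder in the $J_1$–$J_2$ Heisenberg antiferromagnet at large spin

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the quantum $J_1$–$J_2$ Heisenberg model on the square lattice, with $0<|J_1|<2J_2$ and sufficiently large spin, spontaneously breaks the symmetry between the two lattice directions. This holds in the ground state and at all low temperatures. It establishes, for large spin, the phase transition predicted by Chandra, Coleman and Larkin. The proof combines Bogoliubov theory in small boxes with a contour argument, and uses neither reflection positivity nor a spectral gap.

## I. INTRODUCTION

We consider quantum spins $\mathbf S_x$ of magnitude $S$ on $\mathbb Z^2$, with the Hamiltonian
$$H=J_1\sum_{|x-y|=1}\mathbf S_x\cdot\mathbf S_y+J_2\sum_{|x-y|=\sqrt2}\mathbf S_x\cdot\mathbf S_y ,\tag{1.1}$$
each bond being counted once. We set $J_2=1$ and $\gamma=J_1/2$, and assume $0<|\gamma|<1$. A site is even or odd according to the parity of $x_1+x_2$. For a plaquette $p$, let $\mathbf M_p$ and $\mathbf N_p$ be the sums of its two even and of its two odd spins. Up to a constant, $H=\sum_ph_p$, where
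$$h_p=\tfrac12(\mathbf M_p^2+\mathbf N_p^2)+\gamma\,\mathbf M_p\cdot\mathbf N_p\ \ge\ \tfrac12(1-|\gamma|)(\mathbf M_p^2+\mathbf N_p^2).\tag{1.2}$$
The classical ground states are therefore $\mathbf S_x=S\omega_x$, with
$$\omega_x=(-1)^{x_1}a\quad(x\text{ even}),\qquad\omega_x=(-1)^{x_1}b\quad(x\text{ odd}),\tag{1.3}$$
for arbitrary unit vectors $a,b$.

We are interested in the nematic order parameter
$$\sigma_p=\frac1{4S^2}\Big(\sum_{\text{vertical edges of }p}\mathbf S_x\cdot\mathbf S_y-\sum_{\text{horizontal edges of }p}\mathbf S_x\cdot\mathbf S_y\Big).$$
It is invariant under spin rotations and changes sign under the mirror $x_1\leftrightarrow x_2$. In (1.3) it equals $s=a\cdot b$, which the classical energy leaves undetermined.

The selection of a classical ground state by fluctuations is known as order by disorder [1, 2, 3]. For (1.3), spin-wave theory predicts a zero-point energy $Se(s)$ per site, where
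$$e(s)=\frac12\int_{[-\pi,\pi]^2}\frac{dk}{(2\pi)^2}\sqrt{\alpha(k)\beta_s(k)},\tag{1.4}$$
$$\alpha=4\big(1+c_1c_2+\gamma(c_1+c_2)\big),\qquad\beta_s=4\big(1-c_1c_2+\gamma s(c_2-c_1)\big),\qquad c_i=\cos k_i .$$
This is minimal at $s=\pm1$, that is, for vertical or horizontal stripes. Chandra, Coleman and Larkin [4] predicted that the choice between the two becomes long-range order at low temperature, although the spins themselves cannot order at any $T>0$. Numerical support can be found in [5, 6].

By an equilibrium state we mean a translation invariant state that minimizes the free energy per site (the energy per site if $T=0$). We shall prove the following.

**Theorem 1.** *Let $0<|\gamma|<1$ and $\delta>0$. There are $S_0$ and $\theta>0$ such that the following holds for all $S\ge S_0$ and $0\le T\le\theta S$.*

*(a) There are two equilibrium states, mirror images of each other, with $\langle\sigma_p\rangle_+\ge1-\delta$ and $\langle\sigma_p\rangle_-\le-1+\delta$.*

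*(b) There is an even integer $\ell$ such that, on every sufficiently large torus whose side $L$ is a multiple of $\ell$, the Gibbs state (every ground state if $T=0$) satisfies $\big\langle(L^{-2}\sum_p\sigma_p)^2\big\rangle\ge1-\delta$.*

At high temperature the equilibrium state is unique [7], so the model has a phase transition at a positive temperature. For $T>0$ both states in (a) are invariant under spin rotations [8].

The closest earlier theorem is that of Biskup, Chayes and Kivelson [9], who proved this order for classical two-component spins. Biskup, Chayes and Starr [10] transfer classical phase transitions to large quantum spins. They need $T\gg S^{3/2}$ in our units, where the fluctuations are thermal, and they need reflection positivity. The latter also underlies the proofs of Néel order in [11], but it is not known for the quantum model (1.1) in our range of couplings. Quantum Pirogov–Sinai theory [12] treats perturbations of discrete classical models and does not allow for gapless spin waves. To our knowledge, Theorem 1 is the first proof of nematic order in (1.1).

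We do not expect the ranges of $S$ and $T$ to be optimal. The case $S=1/2$ and the nature of the critical point remain open.

Our starting point is the method by which Giuliani and Seiringer [13], following Lieb and Solovej [14], justified Bogoliubov theory for a dense Bose gas. One localizes to small boxes, deduces condensation from a crude energy bound, and uses condensation to obtain the sharp quadratic lower bound. Here $S$ plays the role of the density. We also use two other devices from those papers: the localization of an almost classical observable at negligible cost, and the sliding method of [15]. For box localization in the theory of ferromagnetic spin waves, see [16].

Sections II and III determine the energy up to $o(S)$ per site. This gives order in blocks of side comparable to $\sqrt S$, the width of a domain wall. An error proportional to the volume cannot give more, so in Section IV we only modify states near walls, where every error is proportional to a length. The two phases are related by a lattice symmetry, which does not preserve the shape of a domain. We therefore compare them by induction on the length scale, in the spirit of Pirogov–Sinai theory [17].

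## II. THE UPPER BOUND

Constants $c,C>0$ depend only on $\gamma$, unless a subscript indicates otherwise. For a finite set of sites $Z$ we put $H_Z=\sum_{p\subset Z}h_p$. For an even integer $r$, a *cell* is a translate of $\{0,\dots,r-1\}^2$ by a vector in $r\mathbb Z^2$. The *rim* of $Z$ consists of its sites at sup-distance one from the complement.

Both $\alpha$ and $\beta_s$ are nonnegative for $|s|\le1$. Exchanging $k_1$ and $k_2$ shows that $e$ is even, and differentiating (1.4) gives $e''\le-c$ on $(-1,1)$. With $e_*=e(1)$, it follows that
$$e(s)\ge e_*+c(1-s^2).\tag{2.1}$$

For $u:Z\to\mathbb R^3$ define
$$\mathcal E_Z(u)=S^2\sum_{\text{diagonals}}|u_x-u_y|^2+S\sum_{\text{edges}}|u_x-u_y| ,$$
where the sums run over the bonds of the plaquettes in $Z$.

**Lemma II.1.** *Given $\varepsilon>0$, let $r$ and then $S$ be large enough. For every finite union of cells $Z$ and all unit vectors $u_x$, $x\in Z$, there is a state with*
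$$\langle H_Z\rangle\le(e_*+\varepsilon)S|Z|+C\mathcal E_Z(u),\tag{2.2}$$
*in which every spin on the rim of a cell is in the coherent state along $(-1)^{x_1}u_x$.*

PROOF. We first construct a reference state on one cell $q$, for $u\equiv\mathbf e_3$. Use the Holstein–Primakoff representation about $(-1)^{x_1}\mathbf e_3$. On states with a bounded number of bosons, $h_p/S$ converges as $S\to\infty$ to a quadratic form in canonical variables $\xi_x,\pi_x$. These forms sum to $\frac12(\xi,\alpha\xi)+\frac12(\pi,\beta_1\pi)$.

For $\mu>0$, take the centered, translation invariant Gaussian state in which $\xi$ and $\pi$ have covariances $\frac12[(\beta_1+\mu)/(\alpha+\mu)]^{\pm1/2}$. Its energy per plaquette is at most $e_*+\varepsilon/8$ if $\mu$ is small. Restrict it to $q$ and put the rim in the vacuum, at a cost $C_\mu r$. Then cut off the total boson number at a large value depending on $r$.

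For large $r$, and then large $S$, this gives a spin state with $\langle H_q\rangle\le(e_*+\varepsilon/2)Sr^2$. Its transverse spin components have mean zero, by parity. Thus $|\langle\mathbf M_p\rangle|\le C_r$, while $\mathbf M_p$ and $\mathbf S_x-(-1)^{x_1}S\mathbf e_3$ have second moments at most $C_rS$. The same holds for $\mathbf N_p$, and hence
$$|\langle M_p^iS_x^j\rangle|+|\langle N_p^iS_x^j\rangle|\le C_rS.\tag{2.3}$$

For general $u$ we take a product over cells. If the four spins of $p$ are coherent along $(-1)^{x_1}u_x$, then
$$\langle h_p\rangle\le CS+CS^2\sum_{\text{diagonals of }p}|u_x-u_y|^2.\tag{2.4}$$
This takes care of the at most $C|Z|/r$ plaquettes that meet several cells.

If $\mathcal E_q(u)\ge Sr^2/4$, we use coherent states throughout $q$, and (2.4) gives $\langle H_q\rangle\le C\mathcal E_q(u)$.

Otherwise $u$ varies by at most $C_rS^{-1/2}$ on each sublattice of $q$. The differences $|u_x-u_y|$ along the edges of $q$ then agree up to such an error. In particular, the values of $u$ in $q$ are within distance one of each other. We can therefore choose rotations $R_x$ with $R_x\mathbf e_3=u_x$ and $\|R_x-R_y\|\le C|u_x-u_y|$. We apply them to the reference state.

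Let $x,x'$ be the even and $y,y'$ the odd sites of $p$. The rotations replace $\mathbf M_p$ by $R_x\mathbf M_p+(R_{x'}-R_x)\mathbf S_{x'}$, and similarly for $\mathbf N_p$. By (1.2) and (2.3), the new energy of $p$ is at most
$$(1+C|u_x-u_y|)\langle h_p\rangle_{\rm ref}+CS^2\big(|u_x-u_{x'}|^2+|u_y-u_{y'}|^2\big)+C_r\sqrt S.$$
Summing over $p$ and over the cells gives (2.2). All choices can be made measurable in $u$. ∎

## III. THE LOWER BOUND

### A. A priori bounds

We describe a state by the outcomes $\Omega_x$ of the coherent-state measurement $\frac{2S+1}{4\pi}|\Omega\rangle\langle\Omega|\,d\Omega$ on each spin. We write $\mathbb E$ for the expectation and put $n_x=(-1)^{x_1}\Omega_x$. The upper symbol of $\mathbf S_x$ is $(S+1)\Omega_x$ [18]. For real coefficients $\lambda_x$ this gives
$$(S+1)^2\,\mathbb E\Big|\sum_x\lambda_x\Omega_x\Big|^2=\Big\langle\Big(\sum_x\lambda_x\mathbf S_x\Big)^2\Big\rangle+(S+1)\sum_x\lambda_x^2 .\tag{3.1}$$
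By (1.2), $S^2\mathbb E|n_x-n_y|^2\le C(\langle h_p\rangle+S)$ for each diagonal $xy$ of $p$. Let $Z$ be a rectangle with sides between $2$ and $10r$. Summing along a path of diagonals, we get
$$S^2\,\mathbb E|n_x-n_y|^2\le C_r(\langle H_Z\rangle+S)\qquad\text{for }x,y\in Z\text{ of equal parity}.\tag{3.2}$$
This is the condensation estimate: at energies of order $S$, each sublattice of $Z$ is almost fully ordered.

### B. The quadratic Hamiltonian

Let $a_q$ and $b_q$ be the averages of $n_x$ over the even and the odd sites of a cell $q$, and let $s_q=a_q\cdot b_q\in[-1,1]$. For a union of cells $Z$ define
$$\mathcal G_Z=S^2\sum_{q\sim q'}\big(|a_q-a_{q'}|^2+|b_q-b_{q'}|^2\big)+Sr^2\sum_q(1-s_q^2),$$
where $q\sim q'$ runs over pairs of cells of $Z$ with a common side.

**Lemma III.1.** *Given $\varepsilon>0$, let $r$ and then $S$ be large enough. For every finite union of cells $Z$ and every state,*
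$$\langle H_Z\rangle\ge(e_*-\varepsilon)S|Z|+c\,\mathbb E\mathcal G_Z.\tag{3.3}$$
*The constant $c$ does not depend on $\varepsilon$ or $r$.*

PROOF. There are four partitions of $Z$ into single cells and pairs $q\sim q'$ such that each pair occurs in one of them. Since $h_p\ge0$, we may average over these partitions. It thus suffices to treat one cell or one pair.

Write $H_Z=\frac12\sum_iX_i^2$, with $X=G^{1/2}D\mathbf S$. Here $D$ maps the spins to the vectors $(\mathbf M_p,\mathbf N_p)$, and $G$ acts on each plaquette as $\begin{pmatrix}1&\gamma\\\gamma&1\end{pmatrix}$. Fix an even site $x_0$ and an odd site $y_0$ in $Z$.

If $Z=q\cup q'$, let $\mathbf Y$ be the difference of the averages of $(-1)^{x_1}\mathbf S_x$ over the even sites of $q$ and of $q'$. Define $\mathbf Y'$ in the same way with the odd sites. For a scalar function $f$, the two-dimensional Poincaré inequality bounds the square of such a difference by $C\sum_{\text{diagonals}}|f_x-f_y|^2$, uniformly in $r$. By duality, each component of $\mathbf Y$ and $\mathbf Y'$ has the form $\sum_iv_iX_i$ with $|v|\le C$.

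Let $\Pi$ be the orthogonal projection onto the span of these vectors $v$ and of all coordinates belonging to plaquettes that contain $x_0$ or $y_0$. Its rank is at most $C$. By (3.1),
$$\tfrac12\langle|\Pi X|^2\rangle\ge cS^2\,\mathbb E\big(|a_q-a_{q'}|^2+|b_q-b_{q'}|^2\big)-CS.\tag{3.4}$$
For a single cell we omit the vectors $v$ and use $|\Pi X|^2\ge0$ instead.

The operators $\Pi^\perp X$ do not involve the spins at $x_0$ and $y_0$. We may therefore estimate them in the state conditioned on $\Omega_{x_0},\Omega_{y_0}$, and average afterwards. Let $\mu_x$ be the conditional mean of $\mathbf S_x$. The expected commutators of the operators $\Pi^\perp X$ form the matrix $i\Pi^\perp K(\mu)\Pi^\perp$, where
$$K(\mu)=G^{1/2}DJ(\mu)D^TG^{1/2},\qquad J(\mu)=\bigoplus_x\Big(\sum_k\epsilon_{ijk}\mu_x^k\Big)_{i,j}.$$
Their symmetrized second moments form a matrix that dominates $\pm\frac i2\Pi^\perp K\Pi^\perp$. Taking the trace in an eigenbasis of the latter gives Robertson's inequality [19],
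$$\tfrac12\langle|\Pi^\perp X|^2\rangle\ge\tfrac14\,\mathbb E\,\|\Pi^\perp K(\mu)\Pi^\perp\|_1,\tag{3.5}$$
where $\|\cdot\|_1$ is the trace norm.

Let $\omega$ be given by (1.3) with $a=n_{x_0}$ and $b=n_{y_0}$, and let $s=a\cdot b$. We make three replacements on the right side of (3.5).

1. We replace $\mu$ by $S\omega$. Since $\mu_x=(S+1)\mathbb E[\Omega_x\mid\Omega_{x_0},\Omega_{y_0}]$, the error is at most $C_r(\langle H_Z\rangle+S)^{1/2}$, by (3.2).
2. We remove $\Pi^\perp$, at a cost $CS$.
3. We add the plaquettes that make $Z$ a torus. This changes $K$ by a matrix of rank at most $Cr$ and norm at most $CS$.

The nonzero eigenvalues of the resulting antisymmetric matrix are those of $J(S\omega)D^TGD$, and $D^TGD$ has symbol $\alpha$. The matrix $J$ acts only in the planes orthogonal to the $\omega_x$. In these planes use the bases $(\mathbf f,\omega_x\times\mathbf f)$, where $\mathbf f$ is a unit vector orthogonal to $a$ and $b$. Then $D^TGD$ compresses to $\alpha\oplus\beta_s$, because $\omega_x\cdot\omega_y$ equals $-1$ on diagonals, $-s$ on horizontal edges and $s$ on vertical edges. The eigenvalues are thus $\pm iS\sqrt{\alpha(k)\beta_s(k)}$.

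The Riemann sums for (1.4) converge uniformly in $s$. For large $r$ we obtain
$$\tfrac12\langle|\Pi^\perp X|^2\rangle\ge S|Z|\big(\mathbb E\,e(s)-\varepsilon/2\big)-C_r(\langle H_Z\rangle+S)^{1/2}.$$
Now apply (2.1) and replace $s$ by $s_q$. By (3.2), this produces another error of the same form. Such errors are at most $S^{-1/2}\langle H_Z\rangle+C_r\sqrt S$. Adding (3.4) proves (3.3). ∎

### C. Scalings

From now on $\eta>0$ is a small parameter, on which $c$ and $C$ do not depend. We put $\varepsilon=\eta^5$, choose $r$ as in the two lemmas, and finally take $S$ large. Let $\ell$ be the smallest multiple of $r$ with $\ell\ge\eta^{-3}\sqrt S$. We assume $0\le T\le\varepsilon S$ and set
$$W=S^{3/2}\ell .$$
This is the energy scale of a wall of length $\ell$. Note that $S\ell^2$ is comparable to $\eta^{-3}W$, and that $S\ell$ and $\ell^2$ are $o(W)$ as $S\to\infty$.

A *block* is a translate of $\{0,\dots,\ell-1\}^2$ by a vector in $\ell\mathbb Z^2$. Two blocks are *adjacent* if they have a side or a corner in common. Below, $\Lambda$ is a finite union of blocks, and $\#\Lambda$ is their number. We write $\partial\Lambda$ for the union of the blocks of $\Lambda$ that are adjacent to a block outside $\Lambda$. The square $\{0,\dots,m\ell-1\}^2$ is denoted by $Q_m$.

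With $\operatorname{Ent}$ the von Neumann entropy, define
$$\mathcal F_\Lambda(\rho)=\langle H_\Lambda\rangle_\rho-e_*S|\Lambda|-T\operatorname{Ent}(\rho_\Lambda).$$
This is superadditive in $\Lambda$, since $h_p\ge0$ and the entropy is subadditive.

For a block $B$, the Berezin–Lieb inequality [18] bounds $\operatorname{Tr}e^{-H_B/S}$ by
$$C^{\ell^2}\int\exp\Big(-cS\sum_{\text{diagonals}}|n_x-n_y|^2\Big)\prod_{x\in B}\frac{2S+1}{4\pi}\,d\Omega_x .$$
Keeping only a spanning tree of each sublattice, we find that this is at most $(2S+1)^2C^{\ell^2}$. The Gibbs variational principle and subadditivity then give
$$\operatorname{Ent}(\rho_\Lambda)\le\langle H_\Lambda\rangle/S+C|\Lambda|.\tag{3.6}$$
Together with Lemma III.1, this implies
$$\mathcal F_\Lambda(\rho)\ge c\,\mathbb E\mathcal G_\Lambda-C\eta^2W\,\#\Lambda,\qquad\langle H_\Lambda\rangle\le2\mathcal F_\Lambda(\rho)+CS|\Lambda|.\tag{3.7}$$

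A *$+$ state* on $\Lambda$ is a state whose spins on the rim of $\Lambda$ are coherent along $(-1)^{x_1}\mathbf e_3$. For a *$-$ state* they are coherent along $(-1)^{x_2}\mathbf e_3$. Let $F_\pm(\Lambda)$ be the minimum of $\mathcal F_\Lambda$ over $\pm$ states, and $F_0(\Lambda)$ the minimum over all states. Lemma II.1, its mirror image, and (3.7) give
$$|F_\pm(\Lambda)|\le C\eta^2W\,\#\Lambda.\tag{3.8}$$
States of the same sign on disjoint sets can be joined. Their product again has that sign, and by (2.4),
$$\mathcal F_{\Lambda\cup\Lambda'}(\rho\otimes\rho')\le\mathcal F_\Lambda(\rho)+\mathcal F_{\Lambda'}(\rho')+\eta^2W\,\#\partial\Lambda.\tag{3.9}$$

### D. The cost of a wall

Let $\hat s_q$ be the operator obtained from $s_q$ by replacing each $\Omega_x$ by $\mathbf S_x/(S+1)$. Its upper symbol is $s_q$, so $\|\hat s_q\|\le1$. Let $\hat s_\Lambda$ and $s_\Lambda$ be the averages of $\hat s_q$ and $s_q$ over the cells of $\Lambda$. All the operators $\hat s_\Lambda$ commute.

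**Lemma III.2.** *Let $U$ be one block, or two blocks with a common side. If $\rho$ is supported in the spectral subspace $|\hat s_U|\le1-\eta/2$, then $\mathcal F_U(\rho)\ge c\sqrt\eta\,W$.*

PROOF. We use the argument of Modica and Mortola [20]. Let $\Phi(s)=(3s-s^3)/2$. Since
$$|\Phi(s)-\Phi(s')|\le C(1-s^2)|s-s'|+C|s-s'|^2$$
and $r\le\sqrt S$, we have
$$C\mathcal G_U\ge S^{3/2}r\sum_{q\sim q'}|\Phi(s_q)-\Phi(s_{q'})|\ge cW\sqrt V .$$
Here $V$ is the variance of $\Phi(s_q)$ over the cells of $U$. The last step is the Sobolev inequality $\|f-\bar f\|_2\le C\|\nabla f\|_1$ on a planar grid.

Let $v$ be the average of $1-s_q^2$ over $U$. From $|\Phi(s)-s|\le(1-s^2)/2$ we get $1-s_U^2\le V+3v$. Moreover,
$$W\sqrt v\le\eta^{-3}Wv+\eta^3W\le C\mathcal G_U+\eta^3W .$$
By (3.7), therefore,
$$\mathcal F_U(\rho)\ge cW\,\mathbb E\sqrt{1-s_U^2}-C\eta^2W .$$

The moments $\mathbb Es_U^k$ and $\langle\hat s_U^k\rangle$ differ only through terms with a repeated cell, hence by at most $Ck^2r^2/\ell^2$. Polynomial approximation gives
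$$\mathbb E\sqrt{1-s_U^2}=\Big\langle\sqrt{1-\hat s_U^2}\Big\rangle+o(1)\ge\sqrt{\eta/2}-o(1)$$
as $S\to\infty$, uniformly in the state. ∎

## IV. LONG-RANGE ORDER

### A. Imposing boundary conditions

A wall costs at least $c\sqrt\eta\,W$ per block. We now show that, where the sign of $\hat s_B$ is right, a boundary condition can be imposed at the smaller cost $C\eta W$ per block, whatever the local direction of the spins.

**Lemma IV.1.** *For every state $\rho$ on $\Lambda$ and each sign $\tau$, there is a $\tau$ state $\rho'$ on $\Lambda$ with*
$$\mathcal F_\Lambda(\rho')+W\nu\le\mathcal F_\Lambda(\rho)+C_0W\sum_{B\subset\partial\Lambda}\big(\eta+1-\tau\langle\hat s_B\rangle_\rho\big).\tag{4.1}$$
*Here $\nu$ is the number of blocks of $\Lambda\setminus\partial\Lambda$ on which the marginals of $\rho$ and $\rho'$ differ, and $C_0$ depends only on $\gamma$.*

PROOF. By symmetry we may take $\tau=+$. Put $U=\partial\Lambda$ and $N=\#U$. In the first three steps we assume $\mathcal F_U(\rho)\le\eta^{-1}WN$. By (3.7), this implies
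$$\mathbb E\mathcal G_U\le C\eta^{-1}WN,\qquad\langle H_U\rangle\le CS|U|.\tag{4.2}$$

*Step 1: the new state.* Let $d(x)$ be the sup-distance from $x$ to the complement of $\Lambda$. As in De Giorgi's averaging argument, choose $t$ uniformly among the multiples of $r$ in $[\ell/4,\ell/2]$. The set $Z=\{x\in\Lambda:d(x)\le t\}$ is a union of cells. Perform the coherent-state measurement on $Z$. Its outcomes have the same law as in the measurement of all spins, so (3.2) and (4.2) apply to them.

Let $\bar a_x$ and $\bar b_x$ be the averages of $a_{q(y)}$ and $b_{q(y)}$ over $|y-x|_\infty\le r$, where $q(y)$ is the cell containing $y$. Put
$$j(x)=t-2r-d(x),\qquad\lambda=\eta^{-1}\sqrt S,\qquad\chi=(1-j/\lambda)_+,\qquad\chi'=(1-j/\sqrt S)_+ .$$
For $x\in Z$ define $v_x=n_x$ if $j(x)<0$, and
$$v_x=\mathbf e_3+\chi(x)(\bar a_x-\mathbf e_3)+\mathbf 1_{x\text{ odd}}\,\chi'(x)(\bar b_x-\bar a_x)\qquad\text{if }j(x)\ge0 .$$
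This uses only measured spins. Since $\lambda\le\eta^2\ell$, we have $v=\mathbf e_3$ on the rim of $\Lambda$.

We turn $v$ into a field of unit vectors by the random projection of Hardt, Kinderlehrer and Lin [21]. Choose $z$ uniformly in the ball of radius $1/2$ in $\mathbb R^3$. Let $u_x$ be the point where the ray from $z$ through $v_x$ meets the unit sphere. Then $u_x=v_x$ whenever $|v_x|=1$, and
$$|u_x-u_y|\le C|v_x-v_y|/|v_x-z| .$$
As $|z|^{-2}$ is locally integrable, the mean of $\mathcal E_Z(u)$ over $z$ is at most $C\mathcal E_Z(v)$.

Replace the spins in $Z$ by the state of Lemma II.1, and average over the outcomes, $t$ and $z$. The result is a $+$ state $\rho'$ with $\nu=0$. In the next two steps $\mathbb E$ includes the average over $t$.

*Step 2: the energy of the interpolation.* Consider first the bonds with an endpoint in $\{j<0\}$. At both endpoints, $v$ is an average of nearby values of $n$ on the sublattice of that endpoint. We use (3.2) for the diagonals and the bound $2S$ for the edges. A given plaquette enters these estimates with probability at most $Cr/\ell$. By (4.2), the total contribution to $\mathbb E\mathcal E_Z(v)$ is at most $C_rS\ell N\le\eta WN$.

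For the other bonds, let $\delta_x$ be the maximum of $|\bar a_x-\bar a_y|+|\bar b_x-\bar b_y|$ over $|y-x|_\infty=1$. It is at most $C/r$ times the oscillation of $a_q$ and $b_q$ over the nearby cells. Hence $S^2\sum_x\delta_x^2\le C\mathcal G_U$, where the sum is over $\ell/8\le d(x)\le\ell/2$. We have
$$|v_x-v_y|\le C(\delta_x+\lambda^{-1})\mathbf 1_{j(x)\le\lambda+1}+C|\bar a_x-\bar b_x|\,\mathbf 1_{j(x)\le\sqrt S+1}\times\begin{cases}S^{-1/2}&\text{on diagonals,}\\1&\text{on edges.}\end{cases}$$
On edges we apply the inequality $Sy\le S^2y^2+1$ to the first term. After averaging over $t$, these bonds contribute at most
$$C\frac\lambda\ell\Big(\mathbb E\mathcal G_U+\frac{S^2|U|}{\lambda^2}\Big)+C|U|+CW\frac{r^2}{\ell^2}\sum_{q\subset U}\mathbb E|a_q-b_q| .$$
The first two terms are at most $C\eta WN$. For the third, note that
$$|a_q-b_q|\le\sqrt{2(1-s_q)}\le C(1-s_q)+C\sqrt{1-s_q^2}.$$
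By (4.2), the average of $\mathbb E(1-s_q^2)$ over $U$ is at most $C\eta^2$. Altogether,
$$\mathbb E\mathcal E_Z(v)\le CW\sum_{B\subset U}\big(\eta+1-\langle\hat s_B\rangle_\rho\big).\tag{4.3}$$

*Step 3: the free energy.* At most $C\ell N$ plaquettes meet both $Z$ and $\Lambda\setminus Z$. Their spins in $Z$ have been replaced by the coherent states $|\Omega_x\rangle$. In the two-spin correlations this multiplies each such spin by $S/(S+1)$, so the energy of each of these plaquettes changes by at most $CS$. Applying Lemma II.1 to the new state on $Z$ and Lemma III.1 to the old one, we get
$$\langle H_\Lambda\rangle_{\rho'}-\langle H_\Lambda\rangle_\rho\le2\varepsilon S|U|+C\,\mathbb E\mathcal E_Z(v)+CS\ell N .$$
Only plaquettes inside $U$ are affected, so $\langle H_U\rangle_{\rho'}\le CS|U|$ as well.

The two states have the same marginal on $\Lambda\setminus U$. Subadditivity, the Araki–Lieb inequality and (3.6) give
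$$T\big(\operatorname{Ent}\rho-\operatorname{Ent}\rho'\big)\le T\big(\operatorname{Ent}\rho_U+\operatorname{Ent}\rho'_U\big)\le C\varepsilon S|U|\le C\eta^2WN .$$
With (4.3), this proves (4.1) and fixes $C_0$.

*Step 4: boundary layers of high energy.* Suppose now that $\mathcal F_U(\rho)>\eta^{-1}WN$. We argue by induction on $\#\Lambda$. Apply the lemma to $\Lambda'=\Lambda\setminus U$, which has at most $8N$ boundary blocks, and join the resulting state to a minimizer for $F_+(U)$. By (3.8) and (3.9),
$$\mathcal F_\Lambda(\rho')+W\nu\le\mathcal F_{\Lambda'}(\rho)+(24C_0+9)WN .$$
For small $\eta$, superadditivity shows that the right side is at most $\mathcal F_\Lambda(\rho)$. ∎

### B. Localization of the order parameter

We shall prove by induction that, for every $m$,
$$|F_+(\Lambda)-F_-(\Lambda)|\le\eta^{3/4}W\,\#\partial\Lambda\qquad\text{for all }\Lambda\subset Q_m.\tag{$I_m$}$$
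For $m\le2/\eta$ this follows from (3.8) and $\#\Lambda\le m\,\#\partial\Lambda$. The next lemma shows that $(I_m)$ implies order on scale $m$.

**Lemma IV.2.** *Let $m\ge1/\eta$ and $Q=Q_m$, and assume $(I_m)$.*

*(i) There is a $+$ state $\rho^+$ on $Q$ with $\mathcal F_Q(\rho^+)\le F_0(Q)+C\eta Wm$ and $\langle\hat s_Q\rangle_{\rho^+}\ge1-C\eta$.*

*(ii) The Gibbs state on $Q$ with periodic boundary conditions (every ground state if $T=0$) satisfies $\langle|\hat s_Q|\rangle\ge1-C\eta$.*

PROOF. Let $\mathcal F^\sharp$ be either $\mathcal F_Q$ or the same functional with the plaquettes of the torus added. Let $\rho$ be a minimizer and $F^\sharp$ the minimum. Then $\mathcal F^\sharp\ge\mathcal F_Q$, and by (2.4),
$$F^\sharp\le\mathcal F_Q(\rho')+\eta Wm\qquad\text{for every }\pm\text{ state }\rho'.\tag{4.4}$$

*Step 1: labels and contours.* Choose smooth real functions $g_+,g_0,g_-$ with $g_+^2+g_0^2+g_-^2=1$. We require $g_\pm$ to be supported in $\{\pm s\ge1-\eta\}$, and $g_0$ in $\{|s|\le1-\eta/2\}$. To *measure* a block $B$ is to apply the measurement operators $g_\tau(\hat s_B)$. The outcome $\tau_B$ is the *label* of $B$. These measurements commute, so the labels of all blocks have a joint law.

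One measurement raises the mean of $\mathcal F^\sharp$ by at most $C_\eta S$, in any state. To see this, write $H$ for the free or periodic Hamiltonian on $Q$. From $\|[S_x^i,H]\|\le CS^2$ we get $\|[\hat s_B,H]\|\le CS$. Fourier representation of $g_\tau$ then gives
$$\Big\|\sum_\tau g_\tau(\hat s_B)Hg_\tau(\hat s_B)-H\Big\|\le C_\eta S .$$
The mean entropy falls by at most $\log3$, because the averaged operation is unital and there are three outcomes.

Call a block *correct* if it and all adjacent blocks in $Q$ have the same nonzero label. A *contour* is a component, with respect to adjacency, of the set of incorrect blocks.

*Step 2: exploration.* Measuring every block would cost an energy proportional to the volume, so we measure only some of them. Select each row of blocks independently with probability $\kappa=1/(\eta m)$. Let $\mathcal T$ be the union of $\partial Q$ and the selected rows.

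To *examine* a block is to measure it and the blocks adjacent to it, omitting those already measured. Examine the blocks of $\mathcal T$. Whenever an examined block is incorrect, examine the blocks adjacent to it too.

This procedure reveals the union $\mathcal D$ of all contours that meet $\mathcal T$. Let $w=\#\mathcal D$. Let $\zeta$ denote the record of rows and outcomes, and $\rho_\zeta$ the resulting state. In the rest of this proof, $\mathbb E$ refers to the rows and the labels. At most $C(\#\mathcal T+w)$ blocks are measured. Adding the costs of the successive measurements gives
$$\Delta_\zeta:=\mathcal F^\sharp(\rho_\zeta)-F^\sharp\ge0,\qquad\mathbb E\Delta_\zeta\le C_\eta S\,(m+\mathbb Ew).\tag{4.5}$$

*Step 3: geometry.* Let $\Gamma$ be a contour that misses $\mathcal T$. Its *hull* consists of the blocks that cannot be joined to $\partial Q$ through common sides without meeting $\Gamma$. We use two standard facts [22]. The blocks outside a hull and adjacent to it form a connected set. The hulls of two contours are either nested, or disjoint and not adjacent.

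The blocks just outside the hull of $\Gamma$ are correct, and hence carry a common label. Assign this label to the whole hull, for each maximal hull of this kind, and keep all other labels. This gives a decomposition
$$Q=\Lambda_+\cup\Lambda_-\cup\mathcal D ,$$
in which no block of $\Lambda_+$ is adjacent to one of $\Lambda_-$.

The union of $\mathcal T$, $\mathcal D$ and the blocks adjacent to $\mathcal D$ is connected through sides, contains $\partial Q$, and misses every such $\Gamma$. It therefore lies outside the hulls. Consequently all blocks of $\partial\Lambda_\pm$ have been measured and have label $\pm$. In particular, $\Lambda_\pm$ are determined by $\zeta$.

If $w<m$, some rows and some columns avoid $\mathcal D$. Since they cross, they all lie in $\Lambda_\tau$ for one sign $\tau=\tau(\zeta)$. Each block of $\Lambda_{-\tau}$ then lies in a row and in a column that meet $\mathcal D$. Hence
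$$\#\Lambda_{-\tau}\le w^2,\qquad\#\partial\Lambda_{-\tau}\le12w,\qquad\#\partial\Lambda_\tau\le4m+8w.\tag{4.6}$$
If $w\ge m$, we put $\tau=+$, and (4.6) holds trivially.

*Step 4: removing the contours.* The $3\times3$ neighborhood of an incorrect block contains either a block with label $0$, or two blocks with a common side and opposite labels. These blocks belong to the same contour, and Lemma III.2 applies to them in the state $\rho_\zeta$. We can select at least $cw$ disjoint sets of this kind. Using (3.7) for the other blocks of $\mathcal D$, we get
$$\mathcal F_{\mathcal D}(\rho_\zeta)\ge c\sqrt\eta\,Ww.\tag{4.7}$$
Lemma IV.1, $(I_m)$ and (4.6) give
$$F_\tau(\Lambda_{-\tau})\le F_{-\tau}(\Lambda_{-\tau})+12\eta^{3/4}Ww\le\mathcal F_{\Lambda_{-\tau}}(\rho_\zeta)+C\eta^{3/4}Ww.\tag{4.8}$$

Apply Lemma IV.1 to $\rho_\zeta$ on $\Lambda_\tau$. Join the resulting state to minimizers for $F_\tau(\Lambda_{-\tau})$ and $F_\tau(\mathcal D)$. This produces a $\tau$ state $\rho'_\zeta$ on $Q$. For small $\eta$, the gain (4.7) absorbs all errors proportional to $w$ in (3.8), (3.9), (4.1) and (4.8). By superadditivity,
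$$\mathcal F_Q(\rho'_\zeta)+W\nu+c\sqrt\eta\,Ww\le\mathcal F_Q(\rho_\zeta)+C\eta Wm.\tag{4.9}$$
The marginals of $\rho'_\zeta$ and $\rho_\zeta$ differ on at most $\nu+C(m+w^2)$ blocks.

From (4.4) and (4.9),
$$W\nu+c\sqrt\eta\,Ww\le\Delta_\zeta+C\eta Wm .$$
We insert this into (4.5) and use $S=o(W)$. For large $S$, uniformly in $m$, we find $\mathbb Ew\le Cm$ and $\mathbb E\Delta_\zeta\le\eta^2Wm$. By Markov's inequality, with probability at least $1-\eta$,
$$\Delta_\zeta\le\eta Wm,\qquad w\le C\sqrt\eta\,m,\qquad\nu\le C\eta m.\tag{4.10}$$

*Step 5: the unexplored contours.* If a contour $\Gamma$ meets $k$ rows, its hull has at most $k\,\#\Gamma$ blocks. It misses the selected rows with probability $(1-\kappa)^k$, and
$$k(1-\kappa)^k\le\kappa^{-1}\big(1-(1-\kappa)^k\big).$$
Multiply by $\#\Gamma$ and sum over the contours that miss $\partial Q$. This shows that the expected number of blocks in hulls of unexplored contours is at most $\kappa^{-1}\mathbb Ew\le C\eta m^2$.

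A block whose label differs from $\tau(\zeta)$ lies in such a hull, in $\mathcal D$, or in $\Lambda_{-\tau}$. By (4.6) and (4.10), the expected number of these blocks is at most $C\eta m^2$. The support property of $g_\tau$ gives
$$1-\tau\langle\hat s_B\rangle_{\rho_\zeta}\le\eta+2\,\mathbb P(\tau_B\ne\tau\mid\zeta),$$
and hence
$$\mathbb E\big[1-\tau(\zeta)\langle\hat s_Q\rangle_{\rho_\zeta}\big]\le C\eta.\tag{4.11}$$
The measurements commute with $\hat s_Q$. In the periodic case, (4.11) therefore proves (ii).

In the free case, Markov's inequality provides a record $\zeta$ that satisfies both (4.10) and $\tau\langle\hat s_Q\rangle_{\rho_\zeta}\ge1-C\eta$. Since $m\ge1/\eta$, the state $\rho'_\zeta$ differs from $\rho_\zeta$ on at most $C\eta m^2$ blocks. By (4.9), either $\rho'_\zeta$ or its mirror image has the properties stated in (i). ∎

### C. Sliding and the improved comparison of the two phases

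**Lemma IV.3.** *For $m\ge1/\eta$, $(I_m)$ implies $(I_{2m})$.*

PROOF. Let $f=F_0(Q_m)/m^2$. We shall show that
$$\big|F_\pm(\Lambda)-f\,\#\Lambda\big|\le C\eta W\,\#\partial\Lambda\qquad\text{for all }\Lambda\subset Q_{2m}.\tag{4.12}$$
This implies $(I_{2m})$ for small $\eta$, since $C$ depends on neither $\eta$ nor $m$. By symmetry it suffices to treat $F_+$.

Tile the plane with copies of the state $\rho^+$ of Lemma IV.2, and slide the tiling through its $m^2$ positions relative to the blocks. On average over the positions, every block has $\langle\hat s_B\rangle\ge1-C\eta$. The average of $\langle H_\Lambda\rangle$ is at most
$$m^{-2}\,\#\Lambda\,\big(\langle H_{Q_m}\rangle_{\rho^+}+CS\ell m\big).$$

For the entropy we use Shearer's inequality. If subsets $A_i$ cover each block of $Q_m$ exactly $n$ times, then $\sum_i\operatorname{Ent}(\rho^+_{A_i})\ge n\operatorname{Ent}(\rho^+)$. This follows from the chain rule and strong subadditivity [23]. The intersections of $Q_m$ with the block translates of $\Lambda$ form such a cover, with $n=\#\Lambda$. Hence the average entropy in $\Lambda$ is at least $m^{-2}\#\Lambda\operatorname{Ent}(\rho^+)$.

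The average of $\mathcal F_\Lambda$ is therefore at most $(f+C\eta W/m)\#\Lambda$. Apply Lemma IV.1 in each position and use $\#\Lambda\le2m\,\#\partial\Lambda$. This gives the upper bound in (4.12).

For the lower bound, superadditivity allows us to assume that $\Lambda$ is connected. Let $d\le2m$ be the side, counted in blocks, of the smallest square containing it. Then $d\le\#\partial\Lambda$. Place $n\ge m^2/d^2$ disjoint translates of $\Lambda$ in $Q_{2m}$, and let $\Lambda'$ be the remainder. Since $m\le2nd$,
$$\#\partial\Lambda'\le8m+8n\,\#\partial\Lambda\le Cn\,\#\partial\Lambda .$$
Superadditivity, (3.9), and the upper bound just proved, applied to $\Lambda'$, yield
$$4m^2f\le F_+(Q_{2m})\le nF_+(\Lambda)+f\,(4m^2-n\,\#\Lambda)+C\eta Wn\,\#\partial\Lambda .$$
Dividing by $n$ completes the proof of (4.12). ∎

### D. The thermodynamic limit

We can now prove Theorem 1. By induction, $(I_m)$ holds for all $m$. Lemma IV.2 therefore applies for all $m\ge1/\eta$.

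We first pass from $\hat s_Q$ to the average $\bar\sigma$ of the operators $\sigma_p$ over $Q=Q_m$. By (3.7), (3.8) and (4.4), the states in Lemma IV.2 have energy at most $CS$ per site. If $x,x'$ are the even and $y,y'$ the odd sites of $p$, the upper symbol of $\sigma_p$ is
$$\tfrac14(1+1/S)^2\,(n_x+n_{x'})\cdot(n_y+n_{y'}).$$
By (3.2), its average over $p$ differs from $s_Q$ by at most $C_rS^{-1/2}+C/m$ in mean absolute value. Moreover, the second moments of $\bar\sigma$ and $\hat s_Q$ agree with those of their symbols up to $O(m^{-2})$, since only overlapping terms contribute to the difference. For large $S$ and $m$ we conclude that
$$\langle\bar\sigma\rangle_{\rho^+}\ge1-C\eta,\qquad\langle\bar\sigma^2\rangle_{\rm periodic}\ge1-C\eta .$$
Choosing $C\eta\le\delta$ and $\theta=\eta^5$ proves (b).

For (a), tile the plane with $\rho^+$ and average over all lattice translations. The entropy per site is affine, so the free energy per site of this state is at most
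$$e_*S+\frac{F_0(Q_m)+CWm}{|Q_m|}.$$
By superadditivity, the free energy per site of every translation invariant state is at least $e_*S+F_0(Q_m)/|Q_m|$. Our states thus form a minimizing sequence as $m\to\infty$. The entropy per site is upper semicontinuous [7], so any weak-$*$ limit point is an equilibrium state. It satisfies $\langle\sigma_p\rangle\ge1-\delta$, and its mirror image is the second state. ∎
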